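# Planar maps with high degrees: spherical scaling limits and the exact dense growth rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Budd and Curien determined the growth of the hulls of balls around the root in duals of stable Boltzmann maps of type $a\in(3/2,5/2)\setminus\{2\}$. We strengthen their theorems in both phases. For $a>2$, the rescaled maps are tight, and every subsequential limit is homeomorphic to the sphere (to the plane, for the infinite map) and has Hausdorff dimension $(a-\frac12)/(a-2)$. For $a<2$, their growth constant equals $2\pi\tan\frac{\pi(2-a)}{2(a-1)}$, and their convergence holds almost surely.

## 1. Introduction

Fix an admissible, critical, non-generic weight sequence $q_k\sim c\kappa^{k-1}k^{-a}$ as in [BC]. A rooted bipartite planar map has weight $\prod_f q_{\deg(f)/2}$, the product being over its faces. Let $B_n$ be the associated random map with $n$ vertices, $B_\infty$ its local limit, and $B_n^\dagger,B_\infty^\dagger$ their duals. Put
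$$\alpha=a-\tfrac12,\qquad \beta=a-1,\qquad \gamma=a-2,\qquad d_a=\alpha/\gamma .$$
We call the vertices of the dual map **sites** and its faces **cells**. Thus $B_n^\dagger$ has $n$ cells. Volume means number of cells, and $d$ is the dual graph distance.

### Previous results

In the dilute phase $a>2$, [BC, Theorem 4.2] shows that the hull of the ball of radius $r$ around the root of $B_\infty^\dagger$ has perimeter of order $r^{1/\gamma}$ and volume of order $r^{d_a}$, with scaling limits for both. Budd and Curien conjectured that $n^{-1/d_a}B_n^\dagger$ converges to a "stable sphere", homeomorphic to $\mathbb S^2$ and of dimension $d_a$.

Later work describes the geometry seen from the root much more fully.

- Bertoin, Budd, Curien and Kortchemski [BBCK] proved that the perimeters obtained by slicing at all heights converge to a growth-fragmentation.
- Bertoin, Curien and Riera [BCR] proved invariance principles for the corresponding trees. These give the order of the diameter (see [K2, §1.2]).
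- Kammerer [K2] found the scaling limit of the tree of first-passage geodesics to the root, and proposed a candidate for the limiting metric.

To my knowledge, the topology and dimension of the limits of the full metric spaces have remained open. The *primal* maps, whose metric is very different, are treated in [CMR]. For the boundary case $a=2$, where tightness fails, see [BCM, K1, KKMT].

In the dense phase $a<2$, let $L_r$ and $M_r$ be the half-perimeter and volume of the hull of radius $r$ in $B_\infty^\dagger$. By [BC, Theorem 5.3], $r^{-1}\log L_r\to\mathsf c_a$ and $r^{-1}\log M_r\to\alpha\mathsf c_a$ in probability. The constant $\mathsf c_a\in(0,\infty)$ is defined through a stopped conditioned stable process. I know of no evaluation of it.

### New results

**Theorem 1.** Let $a\in(2,5/2)$. Equip $B_n^\dagger$ with the distance $n^{-1/d_a}d$, and with the measure obtained by putting mass $1/n$ on one site of each cell. These spaces are tight for the Gromov–Hausdorff–Prokhorov topology. Every subsequential limit $(X,\mu)$ almost surely has the following properties.

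1. $X$ is homeomorphic to $\mathbb S^2$.
2. $\mu$ has full support.
3. Every non-empty open subset of $X$ has Hausdorff dimension $d_a$, and $X$ has Minkowski dimension $d_a$.

**Theorem 2.** Let $a\in(2,5/2)$. As $r\to\infty$, the spaces $(B_\infty^\dagger,r^{-1}d)$ are tight for the local pointed Gromov–Hausdorff topology. Every subsequential limit is almost surely homeomorphic to $\mathbb R^2$ and has Hausdorff dimension $d_a$.

**Theorem 3.** Let $a\in(3/2,2)$. Almost surely, $r^{-1}\log L_r\to\mathsf c_a$ and $r^{-1}\log M_r\to\alpha\mathsf c_a$, where
$$\mathsf c_a=2\pi\tan\Big(\frac\pi2\cdot\frac{2-a}{a-1}\Big).$$
Moreover, $L_{r+1}/L_r$ converges in law to the distribution with density
$$\frac{\beta\sin\vartheta}{\pi}\,\frac{u^{\beta-1/2}}{1+2u^\beta\cos\vartheta+u^{2\beta}},\qquad u>0,\quad \vartheta=\pi(2\beta-1).\tag{1}$$

For example, $\mathsf c_{5/3}=2\pi$.

Theorem 1 proves the topology and dimension statements of the stable sphere conjecture for all subsequential limits. It is the analogue of the theorems of Le Gall [LG] and Le Gall–Paulin [LGP] for the Brownian map. **Uniqueness of the limit is not proved here.**

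The main difficulty in Theorem 1 is to control the balls around *all* sites at once. We show that every site of non-macroscopic degree finds a site of much larger degree nearby, before its hull acquires macroscopic volume. Iterating this reduces the uniform estimates to boundedly many sites of macroscopic degree.

Several tools are borrowed. First moment bounds by re-rooting were used for diameters in [K1, K2]. We use regular convergence as in [Mi], and a sphere–plane coupling as in [CLG]. Theorem 3 rests on an exact enumeration of one layer, in the spirit of Krikun's skeleton decomposition [Kr].

Throughout, $c,C$ denote positive constants depending only on $\mathbf q$.

## 2. Preliminaries

### 2.1. Facts about peeling

The facts in this subsection are from [Bu] and [BC, §§2–3]; see also [Cu].

Let $W_n^{(p)}$ be the total weight of the maps with $n$ vertices and root face of degree $2p$, omitting the weight of that face. Let $W^{(p)}=\sum_nW_n^{(p)}$, with $W^{(0)}=1$. Let $|B^{(p)}|$ be a variable with law $(W_n^{(p)}/W^{(p)})_n$. Then $p^{-\alpha}|B^{(p)}|$ converges in law to a positive variable. The formulas
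$$\nu(k)=q_{k+1}\kappa^{-k},\qquad \nu(-k-1)=2W^{(k)}\kappa^{k+1}\qquad(k\ge0)$$
define a probability measure with $\nu(\pm k)\sim c_\pm k^{-a}$. It is centred if $a>2$. Put $h(p)=2p\,4^{-p}\binom{2p}p$ for $p\geq1$, and $h(p)=0$ for $p\le0$. The function $h$ is non-decreasing, and $\sqrt p\le h(p)\le2\sqrt p$ for $p\ge1$.

A connected set of dual edges containing the root site cuts the sphere into discs, called *holes*. The perimeter of a hole is the number of unexplored half-edges pointing into it. Its content is an arbitrary map with that perimeter, whose vertices are the cells in the hole.

A peeling step reveals the edge of one such half-edge. Either it leads to a new site, or it splits the hole in two. In the second case one hole is kept and the other is *filled in*, that is, entirely revealed. In an infinite map we keep the infinite hole. After $i$ steps the explored map $\mathfrak e_i$ has one hole, of perimeter $2P_i$, and there are $V_i$ cells outside it. We write $\Delta P_i=P_{i+1}-P_i$, and likewise for other processes.

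Let $\mathbb P_p$ be the law of the infinite map with root site of degree $2p$. If $\mathfrak e$ has root degree $2p$ and one hole of perimeter $2\ell$, then
$$\mathbb P_p(\mathfrak e\subset B_\infty)=w(\mathfrak e)\,\kappa^{p-\ell}\,h(\ell)/h(p),\tag{2}$$
where $w(\mathfrak e)$ is the product of the weights of its non-root sites. Under $\mathbb P_p$, given the past $\mathcal F_i$, we have $\Delta P_i=k$ with probability $\nu(k)h(P_i+k)/h(P_i)$.

- If $k\ge0$, a site of degree $2(k+1)$ is discovered and $\Delta V_i=0$.
- If $k<0$, then $\Delta V_i$ is distributed as $|B^{(-k-1)}|$.

For a site $f$, let $\mathsf B(f,r)$ be the graph consisting of $f$ and all edges with an endpoint at distance $<r$ from $f$. In the *peeling by layers* from $f$, the half-edges pointing into the hole start at distance $H_i$ or $H_i+1$ from $f$. There are $D_i\ge1$ of the first kind, and one of these is peeled. At time $\theta_r=\min\{i:H_i=r\}$, the hole is a component of the complement of $\mathsf B(f,r)$. In particular $L_r=P_{\theta_r}$ and $M_r=V_{\theta_r}$. Each step removes a half-edge of the first kind, so
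$$\theta_{r+1}-\theta_r\le 2P_{\theta_r}.\tag{3}$$

**From here until Section 7, assume $a\in(2,5/2)$.**

### 2.2. From infinite to finite maps

**Lemma 4.**

(a) For $p,m\ge1$, we have $\kappa^pW_m^{(p)}\le Ch(p)m^{-2-1/\alpha}$. Moreover, $\kappa^pW_m^{(p)}\sim c_*h(p)m^{-2-1/\alpha}$ as $p/m^{1/\alpha}\to0$, for a constant $c_*>0$.

(b) For $s\in\{1,3/2\}$, we have $\mathbb E|B^{(p)}|^s\le C(p+1)^{\alpha s}$.

(c) For some $C_0$, the event $\mathcal E_n$ that $B_n$ has at most $C_0n$ edges has probability tending to 1.

*Proof.* Let $\psi(x)=\sum_k\binom{2k-1}kq_kx^{k-1}$, and let $x(g)$ solve $x(1-\psi(x))=g$. We use the following facts from [BDG] and [BC, proof of Proposition 3.4]:
$$\sum_m mW_m^{(p)}g^m=g\binom{2p}p x(g)^p,\qquad 1-x(1-\psi(x))\sim C(1-4\kappa x)^\alpha\quad\text{as }x\uparrow\tfrac1{4\kappa}.$$
The second shows that $\phi(s)=4\kappa/(1-\psi(s/4\kappa))$ is a probability generating function with $\phi(s)-s\sim C(1-s)^\alpha$. The corresponding law is aperiodic, has mean 1, and lies in the normal domain of attraction of an $\alpha$-stable law. Let $\Sigma_m$ be a sum of $m$ independent variables with this law. Lagrange inversion gives
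$$\kappa^pW_{m+1}^{(p)}=\frac{h(p)}{2m(m+1)}\,\mathbb P(\Sigma_m=m-p).$$
Gnedenko's local limit theorem now gives (a), since the stable density is bounded, continuous and positive at 0.

By (a), $\mathbb P(|B^{(p)}|=m)\le Cp^{\alpha+1}m^{-2-1/\alpha}$. Multiplying by $m^s$ and summing over $m\ge p^\alpha$ gives (b), because $3/2<1+1/\alpha$.

For (c), opening the root edge into a digon identifies $B_n$ with a map counted by $W_n^{(1)}$. Marking faces by a variable $t$ replaces $\psi$ by $t\psi$. So the number of faces of $B_n$ is distributed as a sum of $n-1$ independent geometric variables, with generating function $4\kappa/(1-t(1-4\kappa))$, conditioned on the event $\{\Sigma_{n-1}=n-2\}$. This event has probability at least $cn^{-1/\alpha}$. A Chernoff bound and Euler's formula give (c). ∎

**Lemma 5 (transfer).** Fix a deterministic peeling algorithm, a stopping time $S$, and an event $A\subset\{S<\infty\}$ determined by the exploration up to time $S$. Let $Z$ count the rootings of $B_n$ with root degree $2p$ for which some choice of kept holes realises $A$ and leaves at least $m$ cells in the hole at time $S$. Then
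$$\mathbb E[Z;\mathcal E_n]\le Cn\,p^{-\alpha}(n/m)^3\,\mathbb P_p(A).$$

*Proof.* Let $\mathfrak e$ be a possible value of $\mathfrak e_S$ on $A$, with a hole of perimeter $2\ell$ and $V\le n-m$ cells outside it. By Lemma 4(a) and (2),
$$\mathbb P(\mathfrak e\subset B_n)=q_pw(\mathfrak e)\frac{W^{(\ell)}_{n-V}}{W_n^{(1)}}\le Cq_p\kappa^{-p}h(p)\,(n/m)^3\,\mathbb P_p(\mathfrak e\subset B_\infty).\tag{4}$$
Here $q_p\kappa^{-p}h(p)\le Cp^{-\alpha}$. The events $\{\mathfrak e\subset B_\infty\}=\{\mathfrak e_S=\mathfrak e\}$ are disjoint, so we may sum over $\mathfrak e$. Finally, $B_n$ is invariant under uniform re-rooting and has at most $2C_0n$ rootings on $\mathcal E_n$. ∎

**Lemma 6.** With probability tending to 1, every cell of $B_n^\dagger$ has degree at most $\log^2n$.

*Proof.* In the primal picture a cell is a vertex $v$. Root the map at an edge leaving $v$. Always peel the boundary edge immediately to the left of $v$, and keep the hole containing $v$, until this hole has perimeter zero. No edge at $v$ is revealed by filling in another hole, so this takes at least $\deg v$ steps.

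Under $\mathbb P_p$, if $P_i\ge2$, the two boundary edges at $v$ are glued together with probability $\frac12\nu(-1)h(P_i-1)/h(P_i)\ge c$. If $P_i=1$, then $P_{i+1}\ge2$ with probability at least $c$. Thus $v$ remains on the boundary for $k$ steps with probability at most $Ce^{-ck}$.

Apply Lemma 5 with $m=1$ and sum over $p$. On $\mathcal E_n$, the expected number of cells of degree $>k$ is at most $Cn^4e^{-ck}$. ∎

## 3. Estimates for the peeling by layers

For an integer $x\ge1$, let $\tau_x=\min\{i\ge1:P_i-P_{i-1}\ge x\}$. This is the first step that leads to a new site of degree $>2x$.

**Proposition 7.** For all integers $x\ge p\ge1$ and $r\ge1$, and all reals $v,z\ge1$:

(a) $\mathbb P_p(H_{\tau_x}\ge r)\le Ce^{-cr/x^\gamma}$.

(b) $\mathbb P_p(V_{\tau_x}\ge v)\le C(x^\alpha/v)^{5/4}$.

(c) $\mathbb P_p(V_{\theta_r}<v)\le Cv^{1/d_a}/r$.

(d) $\mathbb P_p(V_{\theta_r}\ge v)\le C\big[(p/z)^{1/2}+(r/z^\gamma)^{1/(2\beta)}+rz^{3/2}/v\big]$.

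It will be essential that the exponent in (b) is larger than 1.

*Proof.* We begin with bounds that hold from any initial state of the exploration. Let $y\ge1$.

*Occupation times.* We claim that
$$\mathbb E\,\#\{i:P_i\le y\}\le Cy^\beta.\tag{5}$$
By dyadic summation it suffices to count the visits to $I=(y/2,y]$. By the strong Markov property we may start in $I$. The function $h$ varies by a bounded factor on $I$. Hence the mean number of visits is at most $C$ times that of the $\nu$-walk killed on entering $\mathbb Z_{\le0}$. At each visit to $I$, this walk is killed at the next step with probability at least $cy^{-\beta}$. This proves (5).

Consequently, if $\mathbb ES\le Ay^\beta$ and $0<b<\beta$, then
$$\mathbb E\sum_{i<S}P_i^{-b}\le(A+C_b)\,y^{\beta-b}.\tag{6}$$
Indeed, the terms with $P_i>y$ contribute at most $y^{-b}\mathbb ES$, and the others are summed dyadically using (5).

*Heights.* As in [BC, Lemma 4.3], put $H_i'=H_i+1-D_i/(2P_i)\in[H_i,H_i+1]$. A step with $\Delta P_i\ge0$ removes one half-edge of height $H_i$. A step with $\Delta P_i<0$ removes at most $2|\Delta P_i|$ of them. In both cases
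$$\Delta H_i'\le\frac{1+|\Delta P_i|}{\max(P_i,P_{i+1})}.$$
Since $\nu$ has a first moment, $\mathbb E[\Delta H'_i\mid\mathcal F_i]\le C/P_i$. By (6), every stopping time $S$ with $\mathbb ES\le Ay^\beta$ satisfies
$$\mathbb E[H_S-H_0]\le C(1+A)y^\gamma.\tag{7}$$

*Volumes.* Let $V_T^y=\sum_{i<T}\Delta V_i\mathbf 1_{P_i\le y}$. A jump of $P$ by $-k<0$ has probability at most $\nu(-k)$. So Lemma 4(b) gives $\mathbb E[(\Delta V_i)^s\mid\mathcal F_i]\le Cy^{\alpha s-\beta}$ on $\{P_i\le y\}$, for $s=1,3/2$. It follows that, for deterministic $T$,
$$\mathbb EV_T^y\le CTy^{1/2},\qquad\text{and}\qquad \mathbb E(V_T^y)^{3/2}\le Cy^{3\alpha/2}\ \text{ if }T\le y^\beta.\tag{8}$$
For the second bound, use $(u+w)^{3/2}\le u^{3/2}+\frac32(u^{1/2}w+w^{3/2})$ and $\mathbb E(V_i^y)^{1/2}\le Cy^{\alpha/2}$. Each step then adds at most $Cy^{3\alpha/2-\beta}$ to the expectation.

*Proof of (a).* Since $h$ is non-decreasing, each step has $\Delta P_i\ge x$ with conditional probability at least $\nu([x,\infty))\ge cx^{-\beta}$. Thus, from any state,
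$$\mathbb P(\tau_x>T)\le e^{-cT/x^\beta}.\tag{9}$$
By (7) and Markov's inequality, the probability of gaining $\lceil Cx^\gamma\rceil$ layers by time $\tau_x$ is at most $1/2$, from any state. Iterate using the strong Markov property.

*Proof of (b).* Put $\lambda=(v/x^\alpha)^{1/24}$. We may assume $\lambda\ge2$. Let $T=\lceil\lambda x^\beta\rceil$ and $y=\lambda^2x$, so that $T\le y^\beta$.

Let $\xi$ have law $\nu$. From $e^u\mathbf 1_{u<1}\le1+u+\min(u^2,|u|)$ and $\mathbb E\xi=0$, we get
$$\mathbb E[e^{\xi/x};\xi<x]\le1+Cx^{-\beta}.$$
Start the $\nu$-walk in $[x,2x]$. By the exponential supermartingale inequality, the probability that it exceeds $y$ within $T$ steps, using only steps $<x$, is at most $Ce^{C\lambda-\lambda^2}$. At that passage time its value is at most $y+x$. So the $h$-transform multiplies this probability by at most $C\lambda$.

Before $\tau_x$, the chain $P$ must visit $[x,2x]$ in order to exceed $y$. Therefore, by the strong Markov property, (8) and (9),
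$$\mathbb P_p(V_{\tau_x}\ge v)\le e^{-c\lambda}+C\lambda e^{C\lambda-\lambda^2}+C\lambda^{3\alpha}(x^\alpha/v)^{3/2}.$$
Since $3\alpha<6$, this proves (b).

*Proof of (c).* Choose $\ell=\lceil Cv^{1/\alpha}\rceil$ such that $\mathbb P(|B^{(j)}|\ge v)\ge1/2$ for all $j\ge\ell$. When $P_i>4\ell$, the next step fills in a hole with half-perimeter in $[\ell,2\ell)$ and at least $v$ cells with probability at least $c\ell^{-\beta}$. Together with (5), this shows that $S_v=\min\{i:V_i\ge v\}$ satisfies
$$\mathbb ES_v\le Cv^{\beta/\alpha}.\tag{10}$$
If $V_{\theta_r}<v$, then $H_{S_v}\ge r$. Apply (7) and Markov's inequality.

*Proof of (d).* Let $g(k)=k/h(k)\asymp\sqrt k$. Since $\nu$ is centred,
$$\mathbb E[g(P_{i+1})-g(P_i)\mid P_i=k]=\frac{\mathbb E(k+\xi)_-}{h(k)}\in[0,Ck^{1/2-\beta}].$$
Take $T=\lceil2rz\rceil$. Doob's inequality and (6), with $y=T^{1/\beta}$, give
$$\mathbb P_p\Big(\max_{i\le T}P_i>z\Big)\le Cz^{-1/2}\big(p^{1/2}+T^{1/(2\beta)}\big).\tag{11}$$
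On the complementary event, (3) gives $\theta_r\le T$, hence $V_{\theta_r}\le V_T^z$. Conclude with (8). ∎

## 4. Uniform control of all hulls

Put $N=n^{1/\alpha}$ and $R=N^\gamma=n^{1/d_a}$. Write $2p(f)$ for the degree of a site $f$, and let
$$\mathcal H_u=\{f:p(f)>uN\}.$$

Build a surface $\mathcal S_n$ by giving the edges of $B_n^\dagger$ length 1 and filling each cell of degree $k$ with a hemisphere whose equator has length $k$. This is a geodesic space homeomorphic to $\mathbb S^2$, and the graph embeds in it isometrically. By Lemma 6 we may assume that all cells have diameter at most $\log^2n=o(R)$.

Let $U(f,r)$ be a component of $\mathcal S_n\setminus\mathsf B(f,r)$ with the most cells. Define $\operatorname{Hull}(f,r)=\mathcal S_n\setminus U(f,r)$, and let $\operatorname{vol}(f,r)$ be its number of cells. We record two properties.

* **(H1)** The hull is contractible. Indeed, $U(f,r)$ is a face of a connected plane graph, so the hull is a deformation retract of the sphere minus a point.
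* **(H2)** If $\operatorname{vol}(f,r)<n/2$, the hull contains the open ball of radius $r-\log^2n$ around $f$. Indeed, a cell meeting that ball has all its edges in $\mathsf B(f,r)$, so it forms a component by itself.

For $0<\delta\le1/4$, define
$$b_\delta(f)=\min\{r\in\mathbb N:\operatorname{vol}(f,r)\ge\delta n\}.$$
Since $\mathsf B(f,r)\subset\mathsf B(f',r+d(f,f'))$, **the function $b_\delta$ is 1-Lipschitz**.

Peel $B_n$ by layers from $f$, always keeping the hole with more cells. Let $\sigma=\min\{i:V_i\ge\delta n\}$. Up to and including time $\sigma$, the kept hole has at least $3n/8$ cells. Moreover, for each of the $2p(f)$ rootings at $f$,
$$b_\delta(f)=H_{\sigma-1}+1.\tag{12}$$
To see this, note that if $\theta_r<\sigma$, the hole at time $\theta_r$ is $U(f,r)$, so $\operatorname{vol}(f,r)<\delta n$. On the other hand, the edges peeled by time $\sigma$ lie in $\mathsf B(f,H_{\sigma-1}+1)$, and they leave no component with more than $(1-\delta)n$ cells.

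Let $A$ be an event determined by time $\sigma$. Dividing the bound of Lemma 5 by $2p$ gives
$$\mathbb E\big[\#\{f:p(f)=p,\ A\text{ occurs for every rooting at }f\};\mathcal E_n\big]\le CN^\alpha p^{-\alpha-1}\,\mathbb P_p(A).\tag{13}$$
In particular,
$$\mathbb E[\#\mathcal H_u;\mathcal E_n]\le Cu^{-\alpha}.\tag{14}$$

### 4.1. Chains of increasing degrees

Fix an integer $K$ with $K^{\gamma/2}\ge4$, and let $t(p)=p^\gamma\log^2(N/p)$. Call a site $f$ with $p(f)\le N/e$ **$\delta$-good** if there is a site $f'$ such that
$$p(f')>Kp(f)\qquad\text{and}\qquad d(f,f')\le\min\{t(p(f)),\,b_\delta(f)\}.$$
For $u\le1/e$, let $\mathcal G(u,\delta)$ be the event that every site outside $\mathcal H_u$ is $\delta$-good.

**Lemma 8.** $\mathbb P(\mathcal E_n\setminus\mathcal G(u,\delta))\le C_\delta u^{\alpha/4}$.

*Proof.* Let $p=p(f)$, $\tau=\tau_{Kp}$ and $r=\lfloor t(p)\rfloor$. Suppose that $\tau\le\min(\sigma,\theta_r)$. The site found at time $\tau$ is at distance at most $H_{\tau-1}+1$ from $f$, so $f$ is good by (12).

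Thus, if $f$ is not good, $\min(\sigma,\theta_r)<\tau$ for every rooting at $f$. By Proposition 7(a,b), this event has $\mathbb P_p$-probability at most
$$\mathbb P_p(V_\tau\ge\delta n)+\mathbb P_p(H_\tau\ge r)\le C_\delta(p/N)^{5\alpha/4}+Ce^{-c\log^2(N/p)}\le C'_\delta(p/N)^{5\alpha/4}.$$
Sum (13) over $p\le uN$. ∎

**Lemma 9.** Let $\rho(u)=C_1u^\gamma\log^2(1/u)$, for a sufficiently large constant $C_1$. On $\mathcal G(u,\delta)$, for every site $f$ there is $f^*\in\mathcal H_u$ such that
$$d(f,f^*)\le\rho(u)R,\qquad b_\delta(f^*)\le2^jb_\delta(f)+2^{-j}\rho(u)R\quad\text{for all integers }j\ge0 .$$

*Proof.* Apply goodness repeatedly to get a chain $f=f_0,f_1,\dots,f_k=f^*$, stopped on entering $\mathcal H_u$. Then $p(f_{k-1-i})\le K^{-i}uN$. For $p\le uN$ we have $t(p)\le C(p/uN)^{\gamma/2}t(uN)$. Summing a geometric series gives
$$d(f,f_{k-j})\le4^{-j}\rho(u)R\qquad(0\le j\le k).$$
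Also $d(f_i,f_{i+1})\le b_\delta(f_i)$, so the Lipschitz property gives $b_\delta(f_{i+1})\le2b_\delta(f_i)$. Hence, for $j\le k$,
$$b_\delta(f^*)\le2^jb_\delta(f_{k-j})\le2^j\big(b_\delta(f)+4^{-j}\rho(u)R\big).$$
For $j>k$, use $b_\delta(f^*)\le2^kb_\delta(f)$. ∎

### 4.2. Absence of bottlenecks

**Proposition 10.**

(i) For every $\delta\in(0,1/4]$, $\ \lim_{\varepsilon\to0}\limsup_n\mathbb P(\min_fb_\delta(f)\le\varepsilon R)=0$.

(ii) For every $\varepsilon>0$, $\ \lim_{\delta\to0}\limsup_n\mathbb P(\max_fb_\delta(f)>\varepsilon R)=0$.

*Proof.* (i) Fix $u$ small and $A$ large. Suppose that $\mathcal G(u,\delta)$ holds and $b_\delta(f)\le\varepsilon R$. Lemma 9, with $4^{-j}\asymp\varepsilon$, gives $f^*\in\mathcal H_u$ with $b_\delta(f^*)\le r:=\lceil C\sqrt\varepsilon R\rceil$. By Lemma 8 and (12)–(14), the probability in (i) is at most
$$o(1)+C_\delta u^{\alpha/4}+CA^{-\alpha}+Cu^{-\alpha}\max_{p\le AN}\mathbb P_p(V_{\theta_r}\ge\delta n).$$
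Apply Proposition 7(d) with $z=\varepsilon^{-1/4}N$, noting that $RN^{3/2}=n$. For large $n$, the maximum is at most
$$C\big(A^{1/2}\varepsilon^{1/8}+\varepsilon^{1/(4\beta)}+\varepsilon^{1/8}/\delta\big).$$
Let $n\to\infty$, then $\varepsilon\to0$, and finally $A\to\infty$ and $u\to0$.

(ii) Take $u$ so small that $\rho(u)<\varepsilon/2$. Suppose that $\mathcal G(u,1/4)$ holds and $b_\delta(f)>\varepsilon R$. By Lemma 9 and the Lipschitz property, some $f^*\in\mathcal H_u$ has $b_\delta(f^*)>\varepsilon R/2$. By (12), (13) and Proposition 7(c), the probability in (ii) is at most
$$o(1)+Cu^{\alpha/4}+Cu^{-\alpha}\delta^{1/d_a}/\varepsilon .$$
Let $n\to\infty$, then $\delta\to0$, then $u\to0$. ∎

**Corollary 11.** For all $\varepsilon,\eta>0$ there are $\varepsilon',\delta'>0$ such that, for large $n$, the following holds with probability at least $1-\eta$. For every site $f$, the set $\operatorname{Hull}(f,\varepsilon'R)$ lies within distance $\varepsilon R$ of $f$, and
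$$\delta'n\le\operatorname{vol}(f,\varepsilon'R)<n/4.$$

*Proof.* By Proposition 10, choose successively $\delta$, then $\varepsilon'<\varepsilon/4$, then $\delta'$, so that with probability at least $1-\eta/2$,
$$\max b_\delta\le\varepsilon R/4,\qquad\min b_\delta>2\varepsilon'R,\qquad\max b_{\delta'}\le\varepsilon'R.$$
The volume bounds follow.

Suppose the hull contains a site $f'$ with $d(f,f')>3\varepsilon R/4$. The connected graph $\mathsf B(f',\varepsilon R/4)$ is disjoint from $\mathsf B(f,\varepsilon'R)$. It contains $f'\notin U(f,\varepsilon'R)$, so it is disjoint from the connected set $U(f,\varepsilon'R)$. Hence
$$\operatorname{vol}(f',\varepsilon R/4)\le\operatorname{vol}(f,\varepsilon'R)<\delta n.$$
This contradicts $b_\delta(f')\le\varepsilon R/4$. Finally, every point of the hull is within $\log^2n$ of one of its sites. ∎

## 5. Proof of Theorem 1

Let $X_n=R^{-1}\mathcal S_n$, and let $\mu_n$ put mass $1/n$ at the pole of each cell. By Lemma 6 it suffices to treat $(X_n,\mu_n)$.

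**Tightness and the upper bound on dimension.** Fix $u_0$ small and $A$ large. By Lemma 8, (14) and Markov's inequality, with probability at least $1-Cu_0^{\alpha/4}-C/A-o(1)$, the event $\mathcal G(u_0,1/4)$ holds and
$$\#\mathcal H_{2^{-j}}\le Aj^22^{j\alpha}\qquad\text{for all }j\ge1.$$
Fix $j$ with $2^{-j}\le u_0$. On this event, for large $n$, Lemma 9 covers $X_n$ by $Aj^22^{j\alpha}$ balls of radius $2\rho(2^{-j})\le Cj^22^{-j\gamma}$. Since $X_n$ is connected, this also bounds its diameter. Gromov's criterion gives tightness.

The covering bounds pass to any subsequential limit $(X,\mu)$. Letting $u_0\to0$ and $A\to\infty$, we find that $X$ almost surely has upper Minkowski dimension at most $\alpha/\gamma=d_a$.

**The lower bound on dimension.** Fix $\eta\in(0,d_a)$. For small $\varepsilon$, put $\delta=\varepsilon^{d_a-\eta}$ and $r=\lceil2\varepsilon R\rceil$. Call a cell *heavy* if the ball of radius $\varepsilon$ around its pole in $X_n$ has mass $>\delta$.

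By (H2), every site $f$ of a heavy cell satisfies $b_\delta(f)\le r$. A site is incident to at most $2p(f)$ cells. By (12) and (13), the expected proportion of heavy cells is therefore at most
$$o(1)+C\sum_{p\ge1}p^{-\alpha}\,\mathbb P_p(V_{\theta_r}\ge\delta n).$$
Apply Proposition 7(d) with $z=(\delta n)^{1/\alpha}$. Then $rz^{3/2}/(\delta n)=r/z^\gamma\to2\varepsilon^{\eta/d_a}$. Since $\alpha>1$, dominated convergence bounds the limsup of the last display by $C\varepsilon^{\eta/(2\beta d_a)}$.

Passing to the limit, by Skorokhod representation and Fatou's lemma,
$$\mathbb E\,\mu\big\{x:\mu(B(x,\varepsilon/2))>2\varepsilon^{d_a-\eta}\big\}\le C\varepsilon^{\eta/(2\beta d_a)}.$$
Apply Borel–Cantelli along $\varepsilon=2^{-j}$, and let $\eta\to0$. Almost surely, for $\mu$-almost every $x$,
$$\liminf_{\varepsilon\to0}\frac{\log\mu(B(x,\varepsilon))}{\log\varepsilon}\ge d_a.$$
By the mass distribution principle, every Borel set of positive measure has Hausdorff dimension at least $d_a$. In particular, $X$ is not a point.

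**Support and topology.** We use the following theorem of Whyburn and Begle, in the form stated in [Mi].

> Let compact geodesic spaces $X_n$, each homeomorphic to $\mathbb S^2$, converge in the Gromov–Hausdorff sense to a space $X$ that is not a point. Suppose that for each $\varepsilon>0$ there is $s>0$ such that, for all large $n$, every loop in $X_n$ of diameter at most $s$ is contractible in its $\varepsilon$-neighbourhood. Then $X$ is homeomorphic to $\mathbb S^2$.

Work on the event of Corollary 11. By (H2), a loop in $X_n$ of diameter at most $\varepsilon'/2$ lies in $\operatorname{Hull}(f,\varepsilon'R)$, where $f$ is a site nearest to the loop. By (H1), the loop is contractible in its $2\varepsilon$-neighbourhood. Also, every ball of radius $2\varepsilon$ contains such a hull, so it has mass at least $\delta'$.

Let $s_{n,k}$ be the supremum of the $s\in[0,1]$ for which both of the following hold in $X_n$:

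- every loop of diameter at most $s$ is contractible in its $1/k$-neighbourhood;
- every ball of radius $1/k$ has mass at least $s$.

We have just shown that, for each $k$, every limit in law of $s_{n,k}$ is almost surely positive. Pass to a further subsequence and realise the convergence of $(X_n,\mu_n,(s_{n,k})_{k\ge1})$ almost surely. The quoted theorem then shows that $X$ is a sphere. The mass bounds show that $\mu$ has full support. Assertion 3 follows from full support and the two dimension bounds. ∎

## 6. Proof of Theorem 2

**A coupling.** Fix $\eta>0$. We claim that there is $M$ such that, for all large integers $s$ and $n=\lceil Ms^{d_a}\rceil$, the maps $B_\infty$ and $B_n$ can be coupled so that their hulls of radius $s$ around the root site agree with probability at least $1-\eta$.

Let $\mathfrak e$ be a possible hull, with half-perimeter $\ell$ and volume $V$. By the equality in (4) and Lemma 4(a),
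$$\frac{\mathbb P(\mathfrak e\subset B_n)}{\mathbb P(\mathfrak e\subset B_\infty)}=\frac{\kappa^\ell W^{(\ell)}_{n-V}}{h(\ell)\,\kappa W_n^{(1)}}\longrightarrow1\qquad\text{as } \frac Vn\to0\text{ and }\frac\ell N\to0.$$
If $V<n/2$ and $\mathfrak e\subset B_n$, then $\mathfrak e$ is the hull of radius $s$ in $B_n$. In $B_\infty$, the variables $P_{\theta_s}/s^{1/\gamma}$ and $V_{\theta_s}/s^{d_a}$ are tight, by (3), (11) and Proposition 7(d). Taking $M$ large proves the claim.

**Local structure.** Fill the cells of $B_\infty^\dagger$ with hemispheres to obtain a surface $\mathcal S_\infty$. When the coupling succeeds, (H2) shows that the balls of radius $s/4$ around the roots of $\mathcal S_\infty$ and $\mathcal S_n$ are isometric. Taking $s=\lceil4Ar\rceil$ for each fixed $A$, we deduce tightness from Theorem 1.

Let $X_\infty$ be a subsequential limit. Take a joint limit of the coupled pairs. With probability at least $1-\eta$, the open ball of radius $A$ in $X_\infty$ is isometric to an open ball in a rescaled copy of a limit from Theorem 1. Here $A$ and $\eta$ are arbitrary. So $X_\infty$ is almost surely a surface without boundary, of Hausdorff dimension $d_a$. It is geodesic and unbounded, hence connected and non-compact.

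**Simple connectivity.** Distances from the root to the sites of its hull are determined by the hull. By the coupling and the diameter bound in Section 5, the hull of radius $s$ in $\mathcal S_\infty$ therefore has diameter $O(s)$ in probability.

Include these rescaled diameters in a Skorokhod representation. By (H1) and (H2), the following then holds almost surely along a subsequence. For each $A$ there is $A'$ such that, for large $r$, every loop in the ball of radius $A$ of $r^{-1}\mathcal S_\infty$ is contractible in the ball of radius $A'$.

Given a loop in $X_\infty$, approximate it by a loop in $r^{-1}\mathcal S_\infty$ and take such a contraction. Triangulate the parameter disc finely. Send its vertices to nearby points of $X_\infty$ and its edges to geodesics, using the original loop on the boundary. The resulting triangles lie in a fixed compact subset of the surface $X_\infty$, and their diameters tend uniformly to 0 as $r\to\infty$. For large $r$ they are all contractible, and hence so is the loop.

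A non-compact, simply connected surface without boundary is homeomorphic to $\mathbb R^2$. ∎

## 7. Proof of Theorem 3

Now let $a\in(3/2,2)$, so that $\beta\in(1/2,1)$. We use three results of [BC].

* **(D1)** Under $\mathbb P_p$, as $p\to\infty$, the ratio $P_{\theta_1}/p$ converges in law to a variable $Y\in(0,\infty)$. By definition, $\mathsf c_a=\mathbb E\log Y$ (Proposition 5.4 and Lemma 5.6).
* **(D2)** $\sup_p\mathbb E_p\log^2(P_{\theta_1}/p)<\infty$ (Lemma 5.7).
* **(D3)** Almost surely, $\log P_i/\log i\to1/\beta$ and $\log V_i/\log i\to\alpha/\beta$ (Lemma 5.8).

The lower bound on $V_i$ in (D3) is only sketched in [BC]. It also follows from (10), whose proof does not use $a>2$, by Markov's inequality and Borel–Cantelli along $v=2^j$.

The main task is to identify the law of $Y$.

### 7.1. Exact enumeration of one layer

Let $o$ be the root site, and let $U$ be the infinite component of the complement of $\mathsf B(o,1)$. The graph $\mathsf B(o,1)$ consists of blocks attached at $o$. Each block is either a loop, or a neighbour of $o$ together with all its edges to $o$.

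Fill in the regions of each block that do not contain $U$, and call the maximal filled blocks *beads*. The beads meet only at $o$ and are cyclically ordered around it. There are three kinds.

1. A loop at $o$, enclosing $i$ further half-edges of $o$. Its interior is an arbitrary map of perimeter $i$.
2. A single edge from $o$ to a site that has $k$ further half-edges, all pointing into $U$.
3. Two parallel edges from $o$ to a site $f$. They enclose $i$ half-edges of $o$ and $j$ half-edges of $f$, and $f$ has $k$ more half-edges pointing into $U$. The interior is an arbitrary map of perimeter $i+j$.

Conversely, take any cyclic sequence of beads with $2p$ half-edges at $o$, one of them marked, and $2\ell\ge2$ half-edges pointing into $U$. It determines a unique hull of radius 1.

Give weight $x\sqrt\kappa$ to each half-edge at $o$, and weight $y/\sqrt\kappa$ to each half-edge pointing into $U$. For even $j$ set
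$$\omega_j=\kappa^{1+j/2}W^{(j/2)},\qquad Q_j=\kappa^{1-j/2}q_{j/2},$$
and set $\omega_j=Q_j=0$ for odd $j$. Along even $j$, both sequences are asymptotic to positive multiples of $j^{-a}$. The generating function of one bead is
$$\Phi(x,y)=\sum_{i\ge0}\omega_ix^{i+2}+\sum_{k\ge0}Q_{k+1}xy^k+\sum_{i,j,k\ge0}\omega_{i+j}Q_{j+k+2}\,x^{i+2}y^k .$$
It converges absolutely on $[-1,1]^2$, since $2\beta>1$. In each monomial, the exponents of $x$ and $y$ have the same parity.

List the beads starting from the marked one. By (2), for $p,\ell\ge1$,
$$\mathbb P_p(P_{\theta_1}=\ell)=\mathsf T(p,\ell)\frac{h(\ell)}{h(p)},\qquad\text{where}\quad\mathsf T(p,\ell)=[x^{2p}y^{2\ell}]\,\frac{x\,\partial_x\Phi}{1-\Phi}.\tag{15}$$

We claim that $\Phi(1,1)=1$. By (15) and (D1),
$$c\le\sum_{\ell\ge1}\mathsf T(p,\ell)=\mathbb E_p\frac{h(p)}{h(P_{\theta_1})}\le h(p).$$
If $\Phi(1,1)<1$, then $\sum_{p,\ell}\mathsf T(p,\ell)/(2p)\le-\log(1-\Phi(1,1))<\infty$. This contradicts the lower bound.

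If $\Phi(1,1)>1$, the total weight of marked bead sequences is infinite at $(x,1)$ for some $x<1$. Appending one or two copies of a fixed bead of the second kind makes the degree of $o$ even and the hole perimeter positive. Hence $\sum_{p,\ell\ge1}\mathsf T(p,\ell)x^{2p}=\infty$. This contradicts the upper bound, and the claim follows.

### 7.2. The singularity of $\Phi$

**Lemma 12.** For $\lambda>0$,
$$\lim_{\varepsilon\downarrow0}\frac{1-\Phi(e^{-\varepsilon},e^{-\lambda\varepsilon})}{1-\Phi(e^{-\varepsilon},1)}=\Psi(\lambda):=\frac{1-2\lambda^\beta\cos\pi\beta+\lambda^{2\beta}}{1+\lambda}.$$

*Proof.* Let $\lambda\ge0$ and write $1-\Phi=\Phi(1,1)-\Phi$. The first two sums in $\Phi$ contribute $O(\varepsilon^\beta)=o(\varepsilon^{2\beta-1})$. The third is a Riemann sum, asymptotic to $C\varepsilon^{2\beta-1}I(\lambda)$, where $C$ does not depend on $\lambda$ and
$$I(\lambda)=\int_{\mathbb R_+^3}\frac{1-e^{-s-\lambda u}}{(s+t)^a(t+u)^a}\,ds\,dt\,du .$$
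This integral is finite because $3/2<a<2$. The bounds $\omega_j,Q_j\le C(1+j)^{-a}$ justify dominated convergence.

To compute $I(\lambda)$, insert $z^{-a}=\Gamma(a)^{-1}\int_0^\infty\xi^\beta e^{-\xi z}d\xi$ twice:
$$\Gamma(a)^2I(\lambda)=\iint_{\mathbb R_+^2}\frac{\xi^\beta\zeta^\beta}{\xi+\zeta}\Big(\frac1{\xi\zeta}-\frac1{(\xi+1)(\zeta+\lambda)}\Big)\,d\xi\,d\zeta .$$
The classical formula
$$\int_0^\infty\frac{\zeta^\beta\,d\zeta}{(\zeta+\xi)(\zeta+\lambda)}=\frac\pi{\sin\pi\beta}\,\frac{\xi^\beta-\lambda^\beta}{\xi-\lambda}$$
shows that $I(\lambda)$ is a constant multiple of
$$\int_0^\infty\Big(\xi^{2\beta-2}-\frac{\xi^\beta(\xi^\beta-\lambda^\beta)}{(\xi+1)(\xi-\lambda)}\Big)d\xi=\int_0^\infty\frac{\lambda^\beta\xi^\beta+(1-\lambda)\xi^{2\beta-1}-\lambda\xi^{2\beta-2}}{(\xi+1)(\xi-\lambda)}\,d\xi.$$
For $\lambda>0$ and $0<|s|<1$,
$$\mathrm{p.v.}\!\int_0^\infty\frac{\xi^s\,d\xi}{(\xi+1)(\xi-\lambda)}=\frac{\pi(1-\lambda^s\cos\pi s)}{(1+\lambda)\sin\pi s}.$$
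Applying this to the three terms gives
$$\frac\pi{1+\lambda}\Big(\frac{\lambda^\beta(1-\lambda^\beta\cos\pi\beta)}{\sin\pi\beta}-\frac{1-\lambda^{2\beta}\cos2\pi\beta}{\sin2\pi\beta}\Big)=-\frac{\pi}{\sin2\pi\beta}\,\Psi(\lambda).$$
Since $I$ is continuous at 0 and $\Psi(0)=1$, we obtain $I(\lambda)/I(0)=\Psi(\lambda)$. ∎

### 7.3. The law of $Y$

Let $F=-\log(1-\Phi)$. For $0<x<1$ and $0<y\le1$, the definition of $\mathsf T$ gives
$$F(x,y)+F(-x,y)=\sum_{p\ge1,\ \ell\ge0}\frac{\mathsf T(p,\ell)}p\,x^{2p}y^{2\ell}.$$
Beads of the second kind ensure that $\Phi(-1,1)<1$, so $F$ is continuous at $(-1,1)$. Take $x=e^{-\varepsilon}$, and subtract the identity at $y=e^{-\lambda\varepsilon}$ from the identity at $y=1$. By (15) and Lemma 12,
$$\sum_{p\ge1}\frac{e^{-2\varepsilon p}}p\,\mathbb E_p\Big[\frac{h(p)}{h(P_{\theta_1})}\big(1-e^{-2\varepsilon\lambda P_{\theta_1}}\big)\Big]\xrightarrow[\varepsilon\to0]{}\log\Psi(\lambda).$$
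Since $1-e^{-u}\le\sqrt u$, the variable in brackets is at most $C\sqrt{\lambda\varepsilon p}$. So by (D1) and dominated convergence, the left side tends to
$$\int_0^\infty \frac{e^{-t}}t\,\mathbb E\big[Y^{-1/2}(1-e^{-\lambda tY})\big]\,dt.$$
Frullani's integral yields
$$\mathbb E\big[Y^{-1/2}\log(1+\lambda Y)\big]=\log\big|1+e^{i\pi(1-\beta)}\lambda^\beta\big|^2-\log(1+\lambda).$$

Multiply by $\lambda^{-s-1}$, with $0<s<\beta$, and integrate. We use
$$\int_0^\infty\log(1+z\lambda)\,\lambda^{-s-1}d\lambda=\frac{\pi z^s}{s\sin\pi s}\qquad(|\arg z|<\pi,\ 0<s<1).$$
The result is
$$\mathbb E\,Y^{s-1/2}=\frac{2\sin(\pi s)\cos(\pi s/\beta-\pi s)}{\sin(\pi s/\beta)}-1=\frac{\sin(2\pi s-\pi s/\beta)}{\sin(\pi s/\beta)}.\tag{16}$$
As a check, the right side equals 1 at $s=1/2$.

The density (1) has the same Mellin transform. This follows by substituting $t=u^\beta$ and using
$$\int_0^\infty\frac{t^b\,dt}{1+2t\cos\vartheta+t^2}=\frac{\pi\sin b\vartheta}{\sin\pi b\,\sin\vartheta}\qquad(0<b<1).$$
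Hence $Y$ has density (1).

The right side of (16) equals $\sin(2\pi s)\cot(\pi s/\beta)-\cos(2\pi s)$. Differentiating at $s=1/2$ gives
$$\mathsf c_a=\mathbb E\log Y=-2\pi\cot\frac\pi{2\beta}=2\pi\tan\frac{\pi(2-a)}{2(a-1)}.$$

### 7.4. Almost sure convergence

The sequence $L_r=P_{\theta_r}$ is a Markov chain with kernel (15), and it tends to infinity by (D3). Thus $L_{r+1}/L_r$ converges in law to $Y$.

By (D1) and (D2), the conditional means of $\log(L_{r+1}/L_r)$ converge almost surely to $\mathsf c_a$, and the conditional variances are bounded. The strong law for martingales gives $r^{-1}\log L_r\to\mathsf c_a$ almost surely. Finally, (D3) gives $\log M_r/\log L_r\to\alpha$ almost surely. ∎
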